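\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\by}{\mathbf y}
\newcommand{\sd}{\mathsf d}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
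\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{ass}[theorem]{Assumption}

\begin{document}
\title{Global existence and scattering for Magnetic-Coriolis waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $3$-D ideal rotating magnetohydrodynamic (MHD) equations near a constant magnetic field parallel to the axis of rotation. Knobel and Yao showed that perturbations of size $\eps$ exist for a time of order $\eps^{-2}/|\log\eps|$. We prove that small, smooth and localized perturbations exist for all time and scatter to linear magneto-Coriolis waves. No symmetry is imposed on the data. The proof combines a bilinear dispersive estimate, a finiteness property of the space-time resonances, and a null structure for horizontal frequencies.
\end{abstract}

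\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A conducting fluid that rotates in a magnetic field, as in a planetary core, carries magneto-Coriolis waves \cite{Leh}. Knobel and Yao \cite{KY} recently proved that these waves decay like $t^{-1}$. This rate is not integrable, and the equations are quadratic and quasilinear, so linear decay does not decide whether small solutions are global. In this paper we show that they are, provided that the data are smooth and localized.

The perturbations $u,b:\R_+\times\R^3\to\R^3$ of the velocity and of the magnetic field $B_0=\alpha e_3$ satisfy
\begin{equation}\label{eq:nl}
\begin{split}
\p_tu+u\cdot\nabla u+2\Omega e_3\times u+\nabla\pi&=(B_0+b)\cdot\nabla b,\\
\p_tb+u\cdot\nabla b&=(B_0+b)\cdot\nabla u,\\
\dive u=\dive b&=0.
\end{split}
\end{equation}
We write $U=(u,b)$. For data of size $\eps$ in $H^N$, $N>6$, that are also small in $W^{N-1,1}$, the main theorem of \cite{KY} gives a lifespan of at least $C\eps^{-2}/|\log\eps|$. Our result makes the lifespan infinite.

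\begin{theorem}\label{thm:main}
There exist $N\in\mathbb N$ and $a>0$ such that the following holds. For $\alpha,\Omega\ne0$ there are $\eps_0,C>0$ such that all divergence-free data with
\[
\eps:=\|\jp x^NU_0\|_{H^N}\le\eps_0
\]
give rise to a unique global solution $U\in C([0,\infty);H^N)$ of \eqref{eq:nl}. For $t\ge0$ and $T\geq1$,
\[
\|U(t)\|_{H^{N-1}}+\jp t^{-C\eps}\|U(t)\|_{H^N}\le C\eps,\qquad
\Big(\frac1T\int_T^{2T}\|U\|_{W^{2,\infty}}^2\,dt\Big)^{1/2}\le\frac{C\eps}T .
\]
Moreover, there is a solution $U_{\rm lin}$ of the linearized equations with
\[
\|U(t)-U_{\rm lin}(t)\|_{L^2}\le C\eps^2\jp t^{-1/2-a}.
\]
\end{theorem}

\begin{remark}
We require more regularity and localization than \cite{KY}, and we do not compute $N$. All small divergence-free Schwartz data are covered. The rescaling $U\mapsto KU(Kt,x)$ shows that divergence-free Schwartz data of any size are global for the parameters $(K\alpha,K\Omega)$ once $K$ is large. As in the lifespan theorem of \cite{KY}, the field is parallel to the axis of rotation. The proof uses this.
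\end{remark}

\subsection{Literature overview}
For $\Omega=0$, global stability goes back to Bardos, Sulem and Sulem \cite{BSS}; see also \cite{HXY,WZ}. It holds because only counterpropagating Alfv\'en waves interact, a property that rotation destroys. Global results for rotating MHD with dissipation can be found in \cite{CY,FL}. For the ideal system \eqref{eq:nl} we know of no lifespan bound beyond that of \cite{KY}.

The closest global results concern the Euler--Coriolis system. They are due to Guo, Pausader and Widmayer \cite{GPW} for axisymmetric data, following \cite{GHPW}, and to Ren and Tian \cite{RT} for general data. We borrow their dyadic decomposition near horizontal frequencies. Our null structure is the analogue of the one found in \cite{RT}, and in the physics literature it is visible in Galtier's interaction coefficients for rotating MHD \cite{Gal}. The proofs in \cite{GPW,RT} depend on a scaling symmetry that \eqref{eq:nl} lacks. In addition, the slow magneto-Coriolis waves have a caustic.

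We also use vector fields \cite{Kla}, normal forms \cite{Sha} and space-time resonances \cite{GMS}. Combining slowly growing energies for the rotation field with a dyadic weighted norm is an idea used in \cite{DIP}.

\subsection{Estimates on dyadic time intervals}
By a rescaling and a reflection we assume from now on that $\alpha=\Omega=1$. Let $\mathbb P$ be the Leray projection. Since $\mathbb P(e_3\times u)=-\p_3\curl^{-1}u$, the system reads
\[
\p_tU=LU+Q(U),\qquad L=\p_3\cC,\qquad \cC(u,b)=(2\curl^{-1}u+b,\,u),
\]
with $Q(U)=(\mathbb P(b\cdot\nabla b-u\cdot\nabla u),\,b\cdot\nabla u-u\cdot\nabla b)$. The self-adjoint multiplier $\cC$ has four eigenvalues, the \emph{branches}
\[
c=\pm\frac{\jp\xi+1}{|\xi|}\quad\text{(fast)},\qquad c=\pm\frac{\jp\xi-1}{|\xi|}\quad\text{(slow)}.
\]
With the spectral projections $\Pi_c$ and $D=-i\nabla$ we have $e^{tL}=\sum_ce^{it\sigma(D)}\Pi_c$, where $\sigma(\xi)=\xi_3c(|\xi|)$. We write $x=(x_h,x_3)$, $\xi=(\xi_h,\xi_3)$ and $\theta=\xi_3/|\xi|$.

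A \emph{box} $p=(c,r,\Theta)$ consists of a branch and dyadic numbers $r>0$, $\Theta\le1$. Let $P_r$ be a smooth projection to $|\xi|\sim r$, and let $P_p$ be $\Pi_cP_r$ followed by a smooth projection to $|\theta|\sim\Theta$. To each box we attach
\[
z=r\Theta,\qquad \Lambda=\begin{cases}1/r&\text{if $c$ is fast and $r<1$},\\1&\text{otherwise.}\end{cases}
\]
Thus $|\xi_3|\sim z$ and $\jp c\sim\Lambda$ on the box. Let $\cR$ be the Lie derivative along $x_1\p_2-x_2\p_1$, and let $\Gamma$ stand for any of $\p_1,\p_2,\p_3,\cR$. With $\beta=10^{-3}$, $s=\frac12+\delta$, a small $\delta>0$ and a large absolute constant $N_0$, we define
\[
\|f\|_Z=\sup_p\sum_{k\le10}\frac{\jp r^{N_0}}{r^{1-\beta}(\Lambda\Theta)^{1/2}}\big\|\jp{(rx_h,zx_3)}^sP_p\cR^kf\big\|_{L^2}.
\]
Let $f(t)=e^{-tL}U(t)$ be the profile. Fix $0\le\psi_0\in C_c^\infty(\frac12,1)$ with integral one, and for dyadic $T\ge1$ set $f_T=\int\psi_0(t)f(Tt)\,dt$.

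\begin{ass}\label{ass}
The solution exists on $[0,T_*]$ with $T_*\ge4$, and $\eps\le\eps_1\ll1$. For all dyadic $1\le T\le T_*$, with $I_T=[T/2,2T]\cap[0,T_*]$,
\begin{enumerate}
\item[(A)] $\|\Gamma^{\le2}U\|_{L^2(I_T;L^\infty)}\le\eps_1T^{-1/2}$;
\item[(B)] $\|f(t)-f(t')\|_{L^2}\le\eps_1T^{-1/2}$ for $t,t'\in I_T$.
\end{enumerate}
\end{ass}

\begin{theorem}\label{thm:dyadic}
There are absolute constants $a_2,a_3>0$ such that the following holds if $\delta$ is small, $N\gg1/\delta$, and $\eps_1$ is small. Let Assumption~\ref{ass} hold, let $T\le T_*$ be dyadic, and suppose that $\|f_{T_1}\|_Z\le\eps_1$ for all dyadic $1\le T_1\le T$. Then
\begin{align}
\|Q(U)\|_{L^2(I_T\times\R^3)}&\lesssim\eps_1^2T^{-1+C\delta},\label{eq:T1}\\
\|f(t)-f(t')\|_{L^2}&\lesssim\eps_1^2T^{-1/2-a_2}&&\text{for }t,t'\in I_T,\label{eq:T2}\\
\|f_{2T}-f_T\|_Z&\lesssim\eps_1^2T^{-a_3}&&\text{if }2T\le T_*.\label{eq:T3}
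\end{align}
\end{theorem}

\subsection{Proof strategy and overview}
In Section~\ref{sec:disp} we show that the $Z$ norm gives the decay (A) and the bilinear bound \eqref{eq:T1}. This bound yields \eqref{eq:T2} only with a small loss in place of the gain $T^{-a_2}$. In Section~\ref{sec:waves} we obtain the gain in two ways. Away from horizontal frequencies, a given output frequency is driven only in a thin region of space-time, which the output wave crosses transversally. Near horizontal frequencies, a null structure allows an energy estimate for $x_3+t\p_3\sigma(D)$. A normal form then upgrades \eqref{eq:T2} to \eqref{eq:T3}, and Theorem~\ref{thm:main} follows by a bootstrap. Three technical lemmas are proved in the appendix.

\section{Preliminaries}

Let $v=\nabla\sigma$, $\kappa(c)=\frac{2c}{1+c^2}$ and $\fg(c)=\frac{(1-c^2)^3}{4c(1+c^2)}$. On every branch $c+|\xi|c'=\kappa(c)$, and
\begin{equation}\label{eq:v}
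\begin{aligned}
|\xi|^2&=\frac{4c^2}{(1-c^2)^2},& v&=ce_3+\fg(c)\xi_3\xi,\\
v_3&=c+\theta^2(\kappa-c),& |v_h|^2&=(v_3-c)(\kappa-v_3).
\end{aligned}
\end{equation}
In particular $|v_3|\gtrsim\min(1,|\xi|)$, and $|v|\lesssim|\xi|$ on the slow branches.

To display the null structure, define the antisymmetric product of pairs
\[
(X,X')\times(Y,Y')=(X\times Y,\ X\times Y'+X'\times Y).
\]
Set $\bw=MU:=(b,\curl u-2b)$ and $\bu=M\cC U=(u,\curl b)$. The induction and vorticity equations become
\begin{equation}\label{eq:flat}
\p_t\bw=\p_3\bu+MQ(U),\qquad MQ(U)=\curl(\bu\times\bw).
\end{equation}
The eigenvectors of $\cC$ satisfy $u=cb$. Hence the symbols of $M\Pi_c$ and $\Pi_cM^{-1}$ have sizes $O(\jp r/\Lambda)$ and $O(\Lambda)$.

\begin{lemma}\label{lem:energy}
Under Assumption~\ref{ass}, for $t\le T_*$ and $k\le N$,
\begin{gather*}
\|\Gamma^{\le N}U\|_2\lesssim\eps\jp t^{C\eps_1},\qquad \||D|^{-1}U\|_2\lesssim\eps\jp t^\delta,\\
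\|xU\|_2\lesssim\eps\jp t^{1+\delta},\qquad\||x|^k\nabla^kU\|_2\lesssim\eps\jp t^{k+\delta}.
\end{gather*}
\end{lemma}

We use two elementary facts about the kernel of $e^{tL}P_p$ for $|t|\le2T$. By integration by parts, it decays rapidly outside the region
\begin{equation}\label{eq:speed}
|x_h|+\Theta|x_3|\lesssim\Theta|c(r)|T+1/r .
\end{equation}
By Minkowski's inequality,
\begin{equation}\label{eq:crude}
\|\jp{(rx_h,zx_3)}^se^{tL}P_pg\|_2\lesssim r^{3/2}\Theta^{1/2}\jp{zc(r)t}^s\|\jp{rx}^sg\|_1 .
\end{equation}
The dispersive estimate of \cite{KY} states that $\|e^{it\sigma(D)}P_rg\|_\infty\lesssim r\jp r^2|t|^{-1}\|g\|_1$. The $TT^*$ argument then gives
\begin{equation}\label{eq:str}
\|e^{tL}P_rg\|_{L^2(I_T;L^\infty)}\lesssim r^{1/2}\jp r\log(2+T)\|g\|_2 .
\end{equation}

\subsection*{Conventions}
For bounded $T$, Theorem~\ref{thm:dyadic} follows from Lemma~\ref{lem:energy} and \eqref{eq:crude}. So let $T$ be large. Time norms are taken over $I=I_T$. We write $X\la Y$ if $X\lesssim T^{C\delta}Y$ with $C$ independent of $\delta$. The exponents $a_0,a_1,\dots$ are absolute, and $\delta$ is chosen after them. We suppress a factor $\eps_1$ in estimates for $U$ and a factor $\eps_1^2$ in estimates for nonlinear terms.

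By Lemma~\ref{lem:energy}, the part of $U$ with frequency or angular mode above $T^\delta$ is $O(T^{-N\delta/2})$. So is the part of $\Pi_cP_rU$ in $|x|>T^{1+\delta}/r$. The part of $U$ with $|\xi|<T^{-20}$ is $O(T^{-19})$. We call such terms \emph{negligible} and drop them, together with kernel tails beyond $T^{C\delta}$ times their natural scale. By \eqref{eq:crude} this is legitimate for the $Z$ norm as well. Thus all frequencies lie in $[T^{-20},T^\delta]$, and a bounded number of derivatives $\Gamma$ costs a factor $\la1$. Dyadic angles below $T^{-1000}$ are negligible in $L^2$ estimates, so dyadic sums also cost a factor $\la1$.

Finally we split
\[
U=V+E,\qquad V=e^{tL}f_T .
\]
Then $\|E\|_2\lesssim T^{-1/2}$ by (B), and $E$ is an average over $t'\in I$ of the Duhamel integrals $\int_{t'}^te^{(t-\tau)L}Q(U)\,d\tau$.

\section{Proof of dispersive estimates}\label{sec:disp}

\subsection{Linear estimates}
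The first lemma reduces each box to a bounded family of phases.

\begin{lemma}\label{lem:pieces}
Each box has a smooth axisymmetric partition into pieces on which
\[
\xi=(l_h\eta_h,l_3\eta_3),\qquad\sigma=\mathrm{const}+l_0\phi(\eta),\qquad|\eta|\lesssim1,\qquad|\nabla_h\phi|\sim|\eta_h|,
\]
with $\phi$ smooth. On a neighbourhood of each piece one of the following holds.
\begin{itemize}
\item \emph{Ring:} $|\eta_h|\sim1$, and $\nabla\phi$ is a diffeomorphism.
\item \emph{Cap:} the piece meets the axis, and $\nabla\phi$ is a diffeomorphism.
\item \emph{Fold:} $|\eta_h|\sim|\p_3^2\phi|\sim1$. There are a smooth axisymmetric function $\sd(\eta)$ with $|\nabla\sd|\sim1$ and smooth functions $\mathsf y,\Xi$ such that
\[
\sd^2=\mathsf y(\nabla\phi),\qquad\eta=\pm\Xi(\nabla\phi,\sd).
\]
Before rescaling, $\Xi(\cdot,0)$ is the same function for all folds.
\end{itemize}
Caps and folds occur only where $|\theta|>\frac12$, and folds only on the slow branches.

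For fast boxes with $r<1$ and $\Theta\sim1$ there are, for each dyadic $\bar\vartheta\in[r,1]$, $O(1)$ pieces with $\max(|\xi_h|/r,r)\sim\bar\vartheta$ and $(l_h,l_3,l_0)=(r\bar\vartheta,r,\bar\vartheta^2)$. For the other boxes there are $O(1)$ pieces, $(l_h,l_3,l_0)=(r,z,z|c(r)|)$, and we put $\bar\vartheta=1$.

The localized kernel of $e^{it\phi(D)}$ is $O(|t|^{-3/2})$ on rings and caps and $O(|t|^{-1})$ on folds. On rings and folds, the two-dimensional kernel with phase $\phi(\eta_1,0,\eta_3)$ is $O(|t|^{-5/6})$. All constants are uniform for $r\le1$ and $O(r^C)$ for $r\ge1$.
\end{lemma}

We measure solutions in the norms
\begin{align*}
\|w\|_\cA&=T^{1/2}\|w\|_{L^2_tL^\infty_x},&\|w\|_{\cM_1}&=T\||x_h|^{-1/2}w\|_{L^\infty_{t,x_3}L^2_{x_h}},\\
\|w\|_\cB&=T^{1/2}\|w\|_{L^\infty_tL^2_x},&\|w\|_{\cM_2}&=T^{1/2}\||x_h|^{1/2}w\|_{L^\infty_tL^2_{x_3}L^\infty_{x_h}}.
\end{align*}
By H\"older's inequality,
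\begin{equation}\label{eq:holder}
T\|w_1w_2\|_{L^2_{t,x}}\lesssim\min\big(\|w_1\|_{\cM_1}\|w_2\|_{\cM_2},\ \|w_1\|_\cB\|w_2\|_\cA\big).
\end{equation}
In the next lemma $T>0$ is arbitrary, because it will be the rescaled time.

\begin{lemma}\label{lem:lin}
Let $w=e^{it\phi(D)}g$, where $\hat g$ is supported in a piece and $\|\jp x^s\cR^{\le5}g\|_2\le1$. For $0<d\lesssim1$ let $w_d=\chi_d(D)w$. Here $\chi_d$ is an axisymmetric cutoff, smooth at scale $d$, to $|\eta_h|\sim d$ on a cap and to $|\sd|\sim d$ on a fold. Then:
\begin{enumerate}
\item[(a)] $\|w\|_\cA\lesssim1$, and $\|w\|_\cA\lesssim\min(T,T^{-\delta/2})$ on rings.
\item[(b)] $\|w\|_{\cM_1+\cB}\lesssim1$ on rings and folds, and $\|w_d\|_{\cM_1+\cB}\lesssim d^{-1/2}$ on caps.
\item[(c)] $\|w\|_{\cM_2}\lesssim1$ on rings and caps, and $\|w_d\|_{\cM_2}\lesssim d^{-1/2}$ on folds.
\item[(d)] On rings and folds, for $\rho,T\gtrsim1$,
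\[
\|w\|_{L^2_tL^\infty(|x_h|\ge\rho)}\lesssim\big(\rho^{-\frac12}T^{-\frac18}+\rho^{-\frac32}T^{\frac12}\big)\|\min(\jp x,T)^{\frac12}\cR^{\le5}g\|_2 .
\]
\end{enumerate}
Up to a constant, $d^\delta w_d$ satisfies the hypothesis on $w$. This remains true for a cutoff to $|\sd|\lesssim d$.
\end{lemma}

\begin{proof}
We may assume that $g$ is a single angular mode $n$, as long as we lose at most $\jp n^3$. Then $|w|$ is axisymmetric. For every real vector function $\Psi(x)$ we have $|\nabla|w||\le|(D-\Psi)w|$, and hence
\begin{equation}\label{eq:dia}
\|w\|^2_{L^\infty_{x_3}L^2_{x_h}}+\||x_h|^{1/2}w\|^2_{L^2_{x_3}L^\infty_{x_h}}\lesssim\|\nabla|w|^2\|_1\lesssim\|w\|_2\|(D-\Psi)w\|_2 .
\end{equation}
For $T\le1$, (a)--(c) follow from this with $\Psi=0$ and from Bernstein's inequality. Let $T\ge1$.

\textbf{Decomposition of the data.} Cut $g$ into dyadic shells $\jp x\sim\ell$ and restore the frequency cutoff. This gives $g=\sum g_\ell$ with $\|\jp x^kg_\ell\|_2\lesssim\ell^{k-s}$ for $k\le2$. For $\chi_d(D)g$ we first merge the shells with $\ell\le1/d$. By the trace theorem, a function bounded in $H^s$ has $L^2$ norm $O(d^{1/2})$ on $\supp\chi_d$. Thus
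\[
\chi_d(D)g=\sum_{\ell\ge1/d}g_\ell,\qquad\|\jp x^kg_\ell\|_2\lesssim d^{-\delta}\ell^{k-s}.
\]
The last assertion of the lemma follows from the bound on the merged term, because $\chi_d(D)$ is bounded for the weight $(|x|+1/d)^s$. In both decompositions
\begin{equation}\label{eq:atoms}
\sum_\ell\|g_\ell\|_2^{1/2}\|(|x|+\ell)g_\ell\|_2^{1/2}\lesssim1 .
\end{equation}
We write $w^\ell=e^{it\phi(D)}g_\ell$.

\textbf{Velocity and position.} Let $\mathsf A=\nabla\phi(D)$ and $\mathsf B=-x/t$, so that $(\mathsf A-\mathsf B)e^{it\phi(D)}=t^{-1}e^{it\phi(D)}x$. If $\Psi(v)=\int e^{i\tau\cdot v}\hat\Psi(\tau)\,d\tau$, then
\begin{equation}\label{eq:comm}
\Psi(\mathsf A)-\Psi(\mathsf B)=i\int\!\!\int_0^1\hat\Psi(\tau)\,e^{i(1-\mu)\tau\cdot\mathsf B}\,\tau\cdot(\mathsf A-\mathsf B)\,e^{i\mu\tau\cdot\mathsf A}\,d\mu\,d\tau .
\end{equation}
Let $\Psi\in C_c^\infty$. Since $\|xe^{i\tau\cdot\mathsf A}g\|_2\lesssim\|xg\|_2+|\tau|\|g\|_2$, we obtain:
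\begin{itemize}
\item[$(*)$] $t|(\Psi(\mathsf A)-\Psi(\mathsf B))e^{it\phi(D)}g|$ is bounded pointwise by a superposition of moduli of free solutions. These have the same frequency support as $g$ and total $L^2$ norm $\lesssim\|\jp xg\|_2$.
\end{itemize}

\textbf{Proof of (c).} On rings and caps, let $\Psi$ extend $(\nabla\phi)^{-1}$. Then $\|(D-\Psi(\mathsf B))w^\ell\|_2\lesssim T^{-1}\|\jp xg_\ell\|_2$. Now \eqref{eq:dia} and \eqref{eq:atoms} give (c). They also give, for $w$ and for $w_d$,
\begin{equation}\label{eq:slice}
\|w\|_{L^\infty_{t,x_3}L^2_{x_h}}\lesssim T^{-1/2}.
\end{equation}

On a fold we treat the two signs of $\sd$ separately. On $\supp\chi_d$ we can write
\[
\eta=\pm\Xi(\nabla\phi,0)+d\,\Psi_d\big(\nabla\phi,d^{-2}\mathsf y(\nabla\phi)\big),
\]
with $\Psi_d$ bounded in $C_c^\infty(\R^4)$. The first term is covered by $(*)$. For the second, use \eqref{eq:comm} with the quadruples $\mathsf A'=(\mathsf A,d^{-2}\mathsf y(\mathsf A))$ and $\mathsf B'=(\mathsf B,d^{-2}\mathsf y(\mathsf B))$. By $(*)$,
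\[
\|(\mathsf A'-\mathsf B')e^{it\phi(D)}g\|_2\lesssim d^{-2}T^{-1}\|\jp xg\|_2 .
\]
The symbol of $\mathsf A'$ has gradient $O(1/d)$ on $\supp\chi_d$, because $\mathsf y(\nabla\phi)=\sd^2$. So there is a real function $\Psi(t,x)$ with
\[
\|(D-\Psi)w^\ell\|_2\lesssim(dT)^{-1}\|(|x|+1/d)g_\ell\|_2 .
\]
Again (c) follows from \eqref{eq:dia} and \eqref{eq:atoms}.

\textbf{Proof of (b).} The bound \eqref{eq:slice} also holds on folds. This follows from van der Corput's lemma in $\eta_3$, Plancherel's theorem in $x_h$, and $\|g\|_{L^1_{x_3}L^2_{x_h}}\lesssim1$. On rings and folds choose $\Psi$ equal to $1$ on the range of $\nabla\phi$ and supported in $|v_h|\gtrsim1$. Then $\Psi(\mathsf B)w$ is bounded in $\cM_1$ by \eqref{eq:slice}. By $(*)$, the remainder has $L^2$ norm at most $\sum\min(1,\ell/T)\ell^{-s}\lesssim T^{-1/2}$.

For $w_d$ on a cap use a cutoff $\Psi(v_h/d)$ to $|v_h|\sim d$. The main part lives in $|x_h|\sim dT$. By \eqref{eq:comm}, the remainder for $w^\ell$ is at most
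\[
\min\big(\|g_\ell\|_2,\ (dT)^{-1}\|(|x|+1/d)g_\ell\|_2\big).
\]
By \eqref{eq:atoms} these bounds sum to $O((dT)^{-1/2})$.

\textbf{Proof of (d).} Insert $J_n(y)=y^{-1/2}\sum_\pm C_{n,\pm}e^{\pm iy}+O(\jp n^3y^{-3/2})$ in the Hankel representation of $w^\ell$. The error gives the second term in (d). The main terms are $|x_h|^{-1/2}$ times two-dimensional solutions, evaluated at $(\pm|x_h|,x_3)$. Let $m_\ell$ be the $L^2$ norm of $g$ on the shell. The two-dimensional data are $O(m_\ell)$ in $L^2(\R^2)$ and $O(\ell m_\ell)$ in $L^1(\R^2)$. The decay $|t|^{-5/6}$, used through $TT^*$ or directly, bounds their evolution in $L^2_tL^\infty$ by
\[
\min(T^{1/12},T^{-1/3}\ell)\,m_\ell .
\]
Summing on both sides of $\ell=T^{5/12}$ gives (d).

\textbf{Proof of (a).} On rings and folds split $w$ as in (b). By (d), $\Psi(\mathsf B)w$ is $O(T^{-5/8})$ in $L^2L^\infty$. By $(*)$ and the analogue of \eqref{eq:str}, the remainder is $O(T^{-s}\log(2+T))$.

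On caps, the decay $|t|^{-3/2}$ implies $\|e^{it\phi(D)}g\|_{L^2L^6}\lesssim\|g\|_2$ by the theorem of Keel and Tao \cite{KT}. Hence, by $(*)$,
\[
\|w^\ell\|_{L^2L^\infty}^2\lesssim\|w^\ell\|_{L^2L^6}\|\nabla|w^\ell|\|_{L^2L^6}\lesssim T^{-1}\|g_\ell\|_2\|\jp xg_\ell\|_2 .
\]
We sum with \eqref{eq:atoms}.
\end{proof}

A \emph{wave} in the box $p$ is a divergence-free vector field $m(D)\varphi(|D_h|/\vartheta r)P_pU$. Here $\varphi$ is a dyadic cutoff, the \emph{angle} $\vartheta\lesssim1$ is dyadic, and the matrix symbol satisfies $|(r\nabla_h)^k(z\p_3)^lm|\lesssim_{k,l}1$. With $V$ in place of $U$ we speak of a \emph{free wave}.

\begin{cor}\label{cor:table}
We have $\|\Gamma^{\le2}V\|_\cA\lesssim\|f_T\|_Z$. Every free wave $W$ can be written as $W^{(1)}+W^{(2)}$ so that, up to a factor $r^{-\beta}$,
\begin{gather*}
\|W\|_\cA\la(r/\Lambda)^{1/2},\qquad\|W^{(1)}\|_{\cM_1}\la(\vartheta\Lambda)^{-1/2},\qquad\|W^{(2)}\|_\cB\la(\vartheta\jp{\vartheta\Lambda})^{-1/2}.
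\end{gather*}
Off the folds, $\|W\|_{\cM_2}\la r^{1/2-\beta}$.
\end{cor}

\begin{proof}
Undoing the rescaling multiplies the norms $\cA,\cB,\cM_1,\cM_2$ by
\[
l_h^2l_3/l_0,\qquad l_h(l_3/l_0)^{1/2},\qquad l_h^{3/2}l_3/l_0,\qquad l_h^{3/2}(l_3/l_0)^{1/2}.
\]
Let $r\le1$. On a piece, the rescaled profile $\hat f_T(l_h\eta_h,l_3\eta_3)$ has size $r^{-1/2-\beta}\Lambda^{1/2}/\bar\vartheta$ in the norm of Lemma~\ref{lem:lin}. Up to $r^{-\beta}$, the bounds of that lemma are therefore multiplied by
\[
r^{\frac12},\ 1,\ 1,\ r^{\frac12}\quad\text{(slow)},\qquad\quad r^2/\bar\vartheta,\ \ r^{\frac12}/\bar\vartheta,\ \ (r/\bar\vartheta)^{\frac32},\ \ r/\bar\vartheta^{\frac12}\quad\text{(fast)}.
\]
Since $\bar\vartheta\ge r$, and $d=\vartheta/\bar\vartheta$ on caps, the bounds on $W$ follow. For the first claim we sum over the boxes. The sum of $\min(l_0T,(l_0T)^{-\delta/2})$ over $\Theta$ is bounded, and the weight $\jp r^{N_0}$ absorbs the losses for $r\ge1$.
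\end{proof}

\subsection{A bilinear estimate}
For two waves we write $r_-=\min r_j$, $r_+=\max r_j$ and $\Lambda_*=\min\Lambda_j$. Thus $\Lambda_*$ is $1$ or $1/r_+$.

\begin{prop}\label{prop:bil}
Any two waves satisfy
\begin{align}
\|P_r(U_1\cdot\nabla U_2)\|_{L^2_{t,x}}&\la T^{-1}r^{1/2}r_-^{1/10}(r_+/\Lambda_*)^{2/3},\label{eq:F1}\\
\|P_r(U_1\cdot\nabla U_2)\|_{L^2_{t,x}}&\la T^{-1}r_-^{-2\beta}\max(\vartheta_1,\vartheta_2)^{1/2},\label{eq:F2}\\
\|U_1\otimes U_2\|_{L^2_{t,x}}&\la T^{-1}r_-^{-2\beta}\qquad\text{if }\Theta_1,\Theta_2\le\tfrac18.\label{eq:F3}
\end{align}
Moreover,
\begin{equation}\label{eq:Q}
\|P_rQ(U)\|_{L^2_{t,x}}\la T^{-1}r^{1/2},\qquad\|U_j\|_\cA\la r_j^{1/2-\beta}.
\end{equation}
In particular \eqref{eq:T1} holds.
\end{prop}

\begin{proof}
We first treat free waves $V_1,V_2$, each supported in one piece, and omit the factor $(r_1r_2)^{-\beta}$. For \eqref{eq:F1} it suffices to prove the bound
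\begin{equation}\label{eq:goal}
T^{-1}(rr_+r_-/\Lambda_*)^{1/2}.
\end{equation}
We do so in all cases but one, in which we prove \eqref{eq:F1} directly.

\textbf{At most one fold.} Name the waves $V',V''$ so that $V'$ is the fold if there is one, and otherwise the wave with the larger angle. Primes mark their parameters, and $\vartheta''\la\vartheta'$. Since $V_1\cdot\nabla V_2=\dive(V_1\otimes V_2)$, the derivative costs at most $r$. It also costs at most $r_+\vartheta'$, because the vertical component of $V_1$ is $-\p_3^{-1}\dive_hV_{1,h}$. By \eqref{eq:holder} and Corollary~\ref{cor:table},
\begin{equation}\label{eq:prod}
T\|V'\otimes V''\|_{L^2_{t,x}}\la\Big(\frac{r''}{\vartheta'}\Big)^{1/2}\min\big(\Lambda_*^{-1/2},(\vartheta'\Lambda')^{-1/2}\big).
\end{equation}
This gives \eqref{eq:F2} and \eqref{eq:F3}. Using $\min(r,r_+\vartheta')\le(rr_+\vartheta')^{1/2}$, it gives \eqref{eq:goal} if $r''\le T^{4\delta}r'$.

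Otherwise $r'=r_-$ and $r\sim r_+$. If $V'$ is fast, the second bound in \eqref{eq:prod} gives $T^{-1}r_+^{3/2}r_-^{1/2}$, which implies \eqref{eq:goal}. If $V'$ is slow, we record the bound $T^{-1}r_+^{3/2}$ and pass to the next case.

\textbf{A slow wave of much lower frequency.} Suppose that the wave $V_-$ of lower frequency is slow and that $r_-\le T^{-4\delta}r_+$. Call the other wave $V_+$, and put $\lambda=T^{-2\delta}r_+$. By \eqref{eq:v}, $|v_3|\lesssim T^{-\delta}\lambda$ for $V_-$ and $|v_3|\gtrsim T^\delta\lambda$ for $V_+$. Also $|\p_3^kv_3|\lesssim z^{-k}|v_3|$ on every box. Integration by parts in $\xi_3$ shows that only the part of each profile in $|x_3|\gtrsim\lambda T$ contributes to the left sides below. The $Z$ norm therefore gives
\[
\|V_-\|_{L^2(|x_3|\ge\lambda T)}\la\Big(\frac{r_-}{\lambda T}\Big)^{1/2},\qquad
\|V_+\|_{L^2(|x_3|\le\lambda T)}\la\Big(\frac{r_+\Lambda_+}{\lambda T}\Big)^{1/2}.
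\]
(If $z\lambda T\la1$ for one of the boxes, its bound holds on all of $\R^3$.) Estimating the other factor in $\cA$, we obtain the bound $T^{-1}r_+(r_-\Lambda_+)^{1/2}$.

This is \eqref{eq:goal} if $\Lambda_+=1$. If $\Lambda_+=1/r_+$, then $V_+$ is not a fold, and the bound $T^{-1}r_+^{3/2}$ is also available. A geometric mean of the two is $T^{-1}r_+^{5/4}r_-^{1/8}$, which implies \eqref{eq:F1}.

\textbf{Two folds with $r_+\le T^{4\delta}r_-$.} Rescale both waves with the same parameters. Call the results $w_1,w_2$, normalized as in Lemma~\ref{lem:lin}. Call the rescaled time $T'$, and put $\varrho=r/r_+$. We must show that
\[
\|P_\varrho(w_1\cdot\nabla w_2)\|_{L^2_{t,x}}\la\varrho^{1/2}/T'.
\]
The part of $w_j$ with $|\sd|\gtrsim\varrho$ is $O(\varrho^{-1/2})$ in $\cM_2$. The part whose profile lies in $|x|\gtrsim\varrho T'$ is $O(\varrho^{-1/2})$ in $\cB$. If $\varrho^2T'\le1$, so is the whole part with $|\sd|\lesssim\varrho$, by the trace theorem. All of these are acceptable by \eqref{eq:holder}, since the divergence form supplies a factor $\varrho$. (After cutting a profile we restore the frequency cutoff and apply $\mathbb P$.)

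We may thus assume that $\varrho^2T'\ge1$ and that $|\sd|\lesssim\varrho$ on the supports. We may also assume that the profiles satisfy $\|\jp xg_j\|_2\lesssim(\varrho T')^{1/2}+\varrho^{-1/2}\lesssim(\varrho T')^{1/2}$. Write $\eta=\pm\Xi(\nabla\phi,0)+\sd\,\Xi_1(\eta)$, and let $\Psi$ be $\Xi(\cdot,0)$ with a cutoff. By $(*)$,
\[
Dw_j=\pm\Psi(-x/t)\otimes w_j+w_j'+e_j,\qquad\|e_j\|_\cB\la\varrho^{1/2},
\]
where $w'_j=(\sd\,\Xi_1)(D)\otimes w_j$. Lemma~\ref{lem:lin}(c) gives $\|w_j'\|_{\cM_2}\la\sum_{d\lesssim\varrho}d^{1/2}\lesssim\varrho^{1/2}$. Taking the trace for $j=1$ and using $\dive w_1=0$, we find $|\Psi\cdot w_1|\lesssim|w_1'|+|e_1|$. Hence
\[
|w_1\cdot\nabla w_2|\la(|w_1'|+|e_1|)|w_2|+|w_1|(|w_2'|+|e_2|),
\]
and \eqref{eq:holder} concludes this case. For two folds \eqref{eq:F2} follows from \eqref{eq:F1}, since $1\la\vartheta_j$.

\textbf{The full solution.} Up to $\mathbb P$, the difference $Q(U)-Q(V)$ is the divergence of products of $E$ with $U$ or $V$. So (A), (B) and \eqref{eq:F1} for free waves give the first bound in \eqref{eq:Q}. By Duhamel's formula and \eqref{eq:str}, the part $E_j=U_j-V_j$ satisfies $\|E_j\|_\cB+\|E_j\|_\cA\la r_j^{1/2}$. This gives the second bound in \eqref{eq:Q}. Every product containing some $E_j$ is then $\la T^{-1}(r_1r_2)^{1/2-\beta}$ in $L^2_{t,x}$. With the factor $\min(r,r_+\max\vartheta_j)$ from the derivative, this is sufficient.
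\end{proof}

\section{Interactions of Magnetic-Coriolis waves}\label{sec:waves}

\subsection{Away from horizontal frequencies}
Fix three branches $\sigma_0,\sigma_1,\sigma_2$, with velocities $v^j=\nabla\sigma_j$. For $\nu\le|\xi^0|\le1/\nu$, let $\cV(\nu,h,\xi^0)$ be the set of all $v^1(\xi^1)$ for which there is a $\xi^2$ such that
\begin{gather*}
\nu\le|\xi^1|,|\xi^2|\le1/\nu,\qquad|\xi^1_h|,|\xi_3^1|\ge\nu,\\
|\xi^1+\xi^2-\xi^0|+|\sigma_1(\xi^1)+\sigma_2(\xi^2)-\sigma_0(\xi^0)|+|v^1(\xi^1)-v^2(\xi^2)|\le h .
\end{gather*}

\begin{lemma}\label{lem:res}
There are $n_0$ and $A_1$ such that for every integer $B$ there is an $A_2$ with the following property. If $\nu$ is small and $h\le\nu^{A_2}$, then $\cV(\nu,h,\xi^0)$ has distance at least $\nu^{A_1}$ from $v^0(\xi^0)$, and it lies within $\nu^B$ of a union of $n_0$ circles about the vertical axis.
\end{lemma}

\begin{prop}\label{prop:gain}
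There is $a_1>0$ such that, if $r,r_1,r_2,\max(z_1,z_2)\ge T^{-a_1}$, then for every interval $J\subset I$
\[
\Big\|\int_Je^{-it\sigma_0(D)}P_r(U_1\cdot\nabla U_2)\,dt\Big\|_2\lesssim T^{-1/2-a_1}.
\]
\end{prop}

\begin{proof}
Let $F=P_r(U_1\cdot\nabla U_2)$, $\mu=T^{-a_1}$ and $\nu=\mu^{C_0}$ with $C_0$ large. We use a small exponent $a_0>0$, and choose $a_1\ll a_0$ at the end. Replace $\mathbf 1_J$ by a function $\psi$ that is supported in $J$, is smooth at scale $T^{1-a_0}$, and differs from $\mathbf 1_J$ on a set of measure $O(T^{1-a_0})$. By \eqref{eq:F1} the error is $\la T^{-1/2-a_0/2}$.

We regard $U_1\cdot\nabla U_2$ as a sum of scalar products $w_1w_2$, so the two factors may be exchanged. Call a wave \emph{oblique} if $|\xi_h|,|\xi_3|\ge10\nu$ on its support.

\textbf{Step 1: neither wave is oblique.} Say $z_1\ge\mu$, so that $|\xi_h^1|\lesssim\nu$. If also $|\xi_h^2|\lesssim\nu$, then \eqref{eq:F2} suffices. Otherwise $|\xi^2_3|\lesssim\nu$. With $\xi^0=\xi^1+\xi^2$ we then have
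\[
\Phi:=\sigma_1+\sigma_2-\sigma_0=\xi_3^1(c_1-c_0)+O(\nu/\mu),\qquad|\xi^0|^2-|\xi^1|^2\gtrsim\mu^2 .
\]
By \eqref{eq:v}, $|\xi|$ is the same function of $c$ on all branches. Hence $|c_1-c_0|\ge\mu^C$, and so $|\Phi|\ge\mu^{C+2}$ if $C_0$ is large. After smooth cutoffs, $1/\Phi$ has a Fourier transform of $L^1$ norm at most $\nu^{-C}$. We integrate by parts in time. By \eqref{eq:Q}, the term with $\psi'$ is at most $\nu^{-C}T^{-1+a_0/2}$ and the cubic terms are at most $\nu^{-C}T^{-3/2}$.

\textbf{Step 2: reduction to localized profiles.} From now on $w_1$ is oblique. The profile of the free part of $w_j$ is $O(\nu^{-C})$ in $L^2$ with the weight $\jp x^{1/2}$. Cut it off to $|x|\lesssim T^{1-2a_0}$. Then restore the cutoff to $|\xi|\sim r_j$ and, for $j=1$, a cutoff to $|\xi_h|,|\xi_3|\ge5\nu$. Let $w^n_j$ be the resulting free solution. Then
\[
\|w_j-w_j^n\|_{L^2_{t,x}}\lesssim\nu^{-C}T^{a_0}.
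\]
We claim that
\begin{equation}\label{eq:near}
\|w_1w_2-w_1^nw_2^n\|_{L^1_tL^2_x}\lesssim\nu^{-C}T^{-1/2-a_0/2}.
\end{equation}

Put $\rho=T^{1-a_0}$ and consider first the region $|x_h|\le\rho$. Oblique frequencies have $|v_h|\ge\nu^C$. So $w_1^n$ is negligible there, and so is the contribution to $w_1$ of its profile in $|x|\ll\nu^CT$. The rest of $w_1$, including its Duhamel part, is a superposition of free solutions of total $L^2$ norm $\nu^{-C}T^{-1/2}$. For oblique frequencies, Plancherel's theorem in $(t,x_2,x_3)$ or $(t,x_1,x_3)$ gives
\[
\|e^{it\sigma(D)}g\|_{L^2(\R\times\{|x_h|\le\rho\})}\lesssim\nu^{-C}\rho^{1/2}\|g\|_2 .
\]
Together with $\|w_2\|_\cA\la1$ this proves \eqref{eq:near} in this region.

For $|x_h|\ge\rho$ write the difference as $w_1(w_2-w_2^n)+(w_1-w_1^n)w_2^n$. The part of $w_2^n$ with $\min(|\xi_h|,|\xi_3|)\le T^{-2a_0}$ has $|v_h|\le\nu^{-C}T^{-2a_0}$, so it is negligible here. The rest of $w_2^n$, and all of $w_1$, lie on rings and folds with constants $T^{Ca_0}$. Lemma~\ref{lem:lin}(d) bounds them by $T^{-5/8+Ca_0}$ in $L^2_tL^\infty(|x_h|\ge\rho)$. For the Duhamel part of $w_1$ this uses \eqref{eq:Q}. So \eqref{eq:near} holds if $a_0$ is small.

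\textbf{Step 3: the resonant region.} Let $B$ be large and let $h=\nu^{A_2}$, with $A_2\gg B$ as in Lemma~\ref{lem:res}. Choose $a_1$ so small that $h\ge T^{-a_0/100}$. Decompose frequency space smoothly into cubes $q$ of side $h^2$, with centres $\xi_q$ and projections $P_q=\tilde P_qP_q$. Let $\chi_q$ be a smooth function of $-x/t$ that equals $1$ within $\nu^B$ of $\cV(\nu,h,\xi_q)$ and vanishes at distances above $3\nu^B$. Let $F^n$ be $F$ with $w_j^n$ in place of $w_j$. We split
\[
P_qF=\tilde P_q\big[\chi_qP_qF+(1-\chi_q)P_q(F-F^n)+(1-\chi_q)P_qF^n\big].
\]
There are at most $h^{-7}$ cubes, so the second term is acceptable by \eqref{eq:near}.

For the third term, decompose $w_j^n$ into cubes $q_j$ too. Each part is negligible outside $|x/t+v^j(\xi_{q_j})|\le\nu^{-C}h^2$, and its time frequency is within $\nu^{-C}h^2$ of $\sigma_j(\xi_{q_j})$. There are three possibilities for a pair that contributes to $P_qF^n$.
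\begin{itemize}
\item The two velocities differ by more than $h/3$. Then the product is negligible.
\item At the centres, $|\Phi|>h/3$. Then the time integral is negligible, because $\psi(1-\chi_q)$ has space-time frequency $O(T^{-1/2})$ up to rapidly decaying tails.
\item $v^1(\xi_{q_1})\in\cV(\nu,h,\xi_q)$. Then the product is negligible on $\supp(1-\chi_q)$.
\end{itemize}

For the first term we claim that
\begin{equation}\label{eq:tube}
\|\chi_qe^{it\sigma_0(D)}\tilde P_qg\|^2_{L^2_{t,x}}\lesssim\nu^{B/2-A_1-C}T\|g\|_2^2 .
\end{equation}
Cut $g$ into spatial cubes of side $\nu^BT$. Up to rapidly decaying tails, the part centred at $x_0$ stays within $O(\nu^BT)$ of $x_0-tv^0(\xi_q)$. These regions have bounded overlap at each time. Such a region meets $\supp\chi_q$ only while $v^0(\xi_q)-x_0/t$ is within $O(\nu^B)$ of $\cV$. By Lemma~\ref{lem:res} this forces $|x_0|\gtrsim\nu^{A_1}T$, so that point moves along a line with speed $\gtrsim\nu^{A_1}/T$. A line meets the $O(\nu^B)$-neighbourhood of a circle of radius at most $\nu^{-C}$ in a set of length $O(\nu^{B/2-C})$. This proves \eqref{eq:tube}.

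By duality and orthogonality in $q$, the first term contributes at most
\[
\nu^{B/4-A_1/2-C}T^{1/2}\|F\|_{L^2_{t,x}}.
\]
By \eqref{eq:F1} this is acceptable for large $B$.
\end{proof}

\subsection{Horizontal frequencies}
We now prove \eqref{eq:T2}. Let $\zeta=T^{-a_1/5}$ and $\lambda=\zeta^{1/20}$. With a bump function $\chi$ equal to $1$ near $0$, set
\[
P^\flat=\chi(D_3/\zeta)\big(1-\chi(|D|/\lambda)\big),\qquad U^\flat=P^\flat U .
\]
We keep these cutoffs fixed for $T^{1/4}\le t\le\sup I$. On this long interval the preceding results apply to each dyadic interval $I_{T_1}$. The operator $P^\flat$ is uniformly bounded on $L^\infty$, and
\[
(\p_t-L)U^\flat=Q(U^\flat)+F,\qquad F=P^\flat\big(Q(U)-Q(U^\flat)\big)-(1-P^\flat)Q(U^\flat).
\]
Expand $F$ or $Q(U)-Q(U^\flat)$ into terms $P_r(U_1\cdot\nabla U_2)$. Each term either has $\min(r,r_-)\lesssim\lambda$, or has all frequencies $\gtrsim\lambda$ and $\max z_j\gtrsim\zeta$. In the first case \eqref{eq:F1} gains $\lambda^{1/10}$. In the second, Proposition~\ref{prop:gain} applies on every $I_{T_1}$. Hence \eqref{eq:T2}, with $a_2=a_1/2000$, will follow from
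\begin{equation}\label{eq:hh}
\|Q(U^\flat)\|_{L^1(I;L^2)}\la\lambda^{1/10}T^{-1/2}.
\end{equation}
In the rest of this subsection $u,b,\bu,\bw$ refer to $U^\flat$.

\textbf{The weighted unknown.} The operator $\cJ=\sum_c\Pi_c(x_3+tv_3(D))\Pi_c$ commutes with $\p_t-L$. By \eqref{eq:v}, on divergence-free fields
\begin{equation}\label{eq:J}
M\cJ=x_3M+tM\cC+tM\mathsf e(D)+\mathsf r(D),\qquad\mathsf e=\sum_c\theta^2(\kappa-c)\Pi_c .
\end{equation}
Here $|M\mathsf e|\la\theta^2$ and $|\mathsf r|\lesssim1+|\xi|^{-1}$. Put $\by=M\cJ U^\flat$ and $\by'=(tM\mathsf e+\mathsf r)U^\flat$. Then $x_3\bw+t\bu=\by-\by'$, and antisymmetry gives
\begin{equation}\label{eq:null}
t\,\bu\times\bw=(\by-\by')\times\bw,\qquad x_3\,\bu\times\bw=\bu\times(\by-\by').
\end{equation}
Let $\mathbf C=M\cC M^{-1}$. By \eqref{eq:flat}, \eqref{eq:J} and \eqref{eq:null},
\begin{equation}\label{eq:y}
(\p_t-\p_3\mathbf C)\by=\cN\by+\mathbf G+M\cJ F,
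\end{equation}
where
\begin{align*}
\cN\by&=\curl(\bu\times\by)+\mathbf C\curl(\by\times\bw),\\
\mathbf G&=-\cN\by'+(tM\mathsf e+\mathsf r)Q(U^\flat)-e_3\times(\bu\times\bw).
\end{align*}

\textbf{The energy.} For a divergence-free pair $\by=(y_1,y_2)$ let
\[
\|\by\|_\cH^2=\|\curl y_1\|_2^2+\|y_1\|_2^2+\|y_1+y_2\|_2^2\sim\|\by\|_{H^1\times L^2}^2 .
\]
Then $\|MX\|_\cH^2=\langle(2-\Delta-\cC\curl)X,X\rangle$. Therefore $\p_3\mathbf C$ is skew-adjoint on $\cH$, and $\|M\Pi_cP_rX\|_\cH\sim\jp r\Lambda^{-1}\|\Pi_cP_rX\|_2$. In components,
\begin{align*}
(\cN\by)_1&=\curl(u\times y_1)+\mathbb P(y_1\times\curl u+y_2\times b),\\
(\cN\by)_2&=\curl(u\times y_2+\curl b\times y_1)+\curl\curl(y_1\times b).
\end{align*}
Modulo terms bounded in $L^2$ by $\|U\|_{W^{2,\infty}}\|\by\|_\cH$, we have $(\cN\by)_1\equiv0$ and
\[
\curl(\cN\by)_1\equiv-u\cdot\nabla\curl y_1+b\cdot\nabla y_2,\qquad(\cN\by)_2\equiv-u\cdot\nabla y_2+b\cdot\nabla\curl y_1 .
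\]
This system is symmetric, so
\begin{equation}\label{eq:sym}
|\langle\cN\by,\by\rangle_\cH|\lesssim\|U\|_{W^{2,\infty}}\|\by\|_\cH^2,
\end{equation}
with a constant independent of $T$.

\textbf{The forcing.} On the support of $P^\flat$ we have $|\theta|\lesssim\zeta/\lambda$, and $Q(U^\flat)$ is supported in $|\xi_3|\lesssim\zeta$. We estimate the two terms of $\mathbf G$ that contain $\mathsf e$ by \eqref{eq:F3} and \eqref{eq:F1}. For the other terms we use (A) and the divergence form of $Q$. The result is
\[
\|\mathbf G\|_{L^1(I_{T_1};\cH)}\la\zeta^{1/2}T_1^{1/2}+\lambda^{-1}.
\]

Next take one term of $F$ on $I_{T_1}$, projected on one branch. The profile $\cD$ of its Duhamel integral is negligible outside $|x|\la T_1/r_++\Lambda T_1+1/r$. So its contribution to the Duhamel integral of $M\cJ F$ is $\la(T_1/r_++1/r)\|\cD\|_2$ in $\cH$. The divergence form and \eqref{eq:Q} give $\|\cD\|_2\la r$, which controls the term with $1/r$. For the other term, \eqref{eq:F1} gives
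\[
(T_1/r_+)\|\cD\|_2\la T_1^{1/2}r^{1/6}r_-^{1/10}.
\]
If $\min(r,r_-)\gg\lambda$ we use Proposition~\ref{prop:gain} instead, which gives $\lambda^{-1}T_1^{1/2-a_1}$. Altogether, the Duhamel integral $\by_F$ of $M\cJ F$ from time $T^{1/4}$ satisfies
\[
\|\jp D\by_F\|_\cH\la\lambda^{1/10}T^{1/2}.
\]

\textbf{Conclusion.} The difference $\by-\by_F$ solves \eqref{eq:y} with $\cN\by_F$ in place of $M\cJ F$. By Lemma~\ref{lem:energy}, $\|\by(T^{1/4})\|_\cH\la T^{1/4}$. By \eqref{eq:sym} and (A), Gr\"onwall's inequality loses only $T^{C\eps_1}$. Hence $\|\by\|_\cH\la\lambda^{1/10}T^{1/2}$ on $I$. Finally, \eqref{eq:null} gives
\[
tQ(U^\flat)=M^{-1}\curl\big((\by-\by')\times\bw\big).
\]
The term with $\by$ is bounded in $L^2$ by $\|U\|_{W^{1,\infty}}\|\by\|_\cH$. The term with $\by'$ is estimated like $\mathbf G$. This proves \eqref{eq:hh}, and hence \eqref{eq:T2}.

\subsection{Propagation of the weighted norm}
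It remains to prove \eqref{eq:T3}. For some $\psi_1\in C_c^\infty(\frac12,2)$ and every box $p$,
\[
\cD:=P_p(f_{2T}-f_T)=\int\psi_1(t/T)e^{-tL}P_pQ(U)\,dt .
\]
The factors $\jp r^{N_0}\cR^k$ cost $\la1$. So it suffices to show that
\begin{equation}\label{eq:Zgoal}
\|\jp{(rx_h,zx_3)}^s\cD\|_2\la T^{-2a_3}r^{1-\beta}(\Lambda\Theta)^{1/2}.
\end{equation}

Let first $r\le T^{-9/10}$. Lemma~\ref{lem:energy} gives $\|\jp{rx}^sU\otimes U\|_1\la T^{1/20}$. By \eqref{eq:crude}, the left side of \eqref{eq:Zgoal} is $\la r^{5/2}\Theta^{1/2}T^{21/20}$ on the slow branches and $\la r^{5/2}\Theta^{1/2}T^{31/20}$ on the fast ones. This gives \eqref{eq:Zgoal} with the gain $T^{-1/4}$.

Now let $r\ge T^{-9/10}$, and put
\[
\rho_0=\Lambda\Theta T+1/r,\qquad\mathsf m=(r\Lambda\Theta/\rho_0)^{1/2}.
\]
Let $S_\rho$ be the shell $\rho_0+|x_h|+\Theta|x_3|\sim\rho$, and let $\gamma=\rho_0/\rho$. Only shells with $\rho\la T/r$ matter, so $\gamma\ge T^{-2}$. We will prove
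\begin{equation}\label{eq:shell}
\|\cD\|_{L^2(S_\rho)}\la\mathsf m\gamma^{1/2+a_2/2}.
\end{equation}
On the other hand, $\Pi_cP_r(f_{2T}-f_T)$ is negligible outside $|x|\la T/r$. So \eqref{eq:T2} and Bernstein's inequality in $x_3$ give
\[
\|\cD\|_2\la\min(1,\Theta T)^{1/2}T^{-1/2-a_2}\la\mathsf m\,r^{-1}T^{-a_2}.
\]
Take a geometric mean, with a small weight on the last bound. For some $a_3>0$ we get $\|\cD\|_{L^2(S_\rho)}\la\mathsf m\gamma^{1/2}r^{-\beta}T^{-2a_3}$. Multiplying by $(r\rho)^s\la(r\rho)^{1/2}$ gives \eqref{eq:Zgoal}.

To prove \eqref{eq:shell}, decompose both inputs of $Q$ into boxes. For each branch and radius, merge all boxes with $\Theta_j\le1/T$ into one, and assign to it $\Theta_j=1/T$. Write $U_j=P_{p_j}U$ and assume $z_1\ge z_2$. Let $\cD_{12}$ be the contribution of the symmetrized pair, whose source is
\[
M^{-1}\curl(\bu_1\times\bw_2+\bu_2\times\bw_1).
\]
After applying $P_r$, the source is negligible outside $|x|\la T/r_+$. By Bernstein's inequality in $x_3$, the projection $P_p$ therefore gains
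\begin{equation}\label{eq:bern}
\min(1,zT/r_+)^{1/2}\la(\Lambda\Theta T/\rho_0)^{1/2}r_+^{-1/2}.
\end{equation}
With and without this gain, \eqref{eq:F1} gives
\begin{equation}\label{eq:D12}
\|\cD_{12}\|_2\la\mathsf m\,r_-^{1/10}\Lambda_*^{-2/3},\qquad\|\cD_{12}\|_2\la(r/T)^{1/2}r_+^{2/3}.
\end{equation}
The first bound suffices if $1\la\gamma$ or $r_-\le\gamma^{10}$. The second is $\la\mathsf m\gamma^{2/3}$ if $r_+\la\Theta T/\rho$. We exclude these cases. Then, by \eqref{eq:speed}, only the part of the products in $|x_h|\sim\rho$ contributes to $S_\rho$.

\textbf{Case $z_1\Lambda_*^2T\ge\gamma^{1/5}\rho$.} Here $p_1$ is not a merged box. Indeed, a merged box has $z_1\Lambda_*^2T\la1/r\le\gamma\rho$. Put $\mathbf X=\p_3^{-1}\bw_1$ and $\mathbf G_j=MP_{p_j}Q(U)$. From $\p_t\bw_j=\p_3\bu_j+\mathbf G_j$ we obtain
\[
\bu_1\times\bw_2+\bu_2\times\bw_1=\p_t(\mathbf X\times\bw_2)-\p_3(\mathbf X\times\bu_2)-\mathbf X\times\mathbf G_2-\p_3^{-1}\mathbf G_1\times\bw_2 .
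\]
The symbol of $\p_3^{-1}MP_{p_1}$ is $\la(z_1\Lambda_1)^{-1}$. The curls of the first two products are covered by \eqref{eq:F1}. After integration by parts, $\p_t$ and $\p_3$ cost a factor $\la\Theta+1/T$. By \eqref{eq:Q}, $P_r\curl$ of the last two products is
\[
\la(z_1\Lambda_1)^{-1}r(r_1r_2)^{1/2-\beta}T^{-3/2}\qquad\text{in }L^1_tL^2_x .
\]
The gain \eqref{eq:bern} applies to all four terms, and $\Pi_cM^{-1}$ costs $\Lambda$. So the first bound in \eqref{eq:D12} also holds with the extra factor
\[
\frac{\Lambda(\Theta+1/T)}{z_1\Lambda_1}\la\frac{\rho_0}{Tz_1\Lambda_*}\le\gamma^{4/5}\Lambda_* .
\]
Hence $\|\cD_{12}\|_2\la\mathsf m\Lambda_*^{-2/3}\min(1,\gamma^{4/5}\Lambda_*)\le\mathsf m\gamma^{8/15}$, which suffices.

\textbf{Case $z_1\Lambda_*^2T\le\gamma^{1/5}\rho$.} Name the inputs $U',U''$ so that $\Lambda'=\Lambda_*$. The free part $V'$ has horizontal speed $\lesssim z_1\Lambda_*^2\ll\rho/T$. By \eqref{eq:speed}, only its profile in $|x_h|\gtrsim\rho$ reaches $|x_h|\sim\rho$, unless $r'\rho\la1$. In either situation the $Z$ norm gives
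\[
\|V'\|_{L^2(|x_h|\sim\rho)}\la r_-^{-\beta}(\Lambda_*z_1/\rho)^{1/2}\le T^{-1/2}\gamma^{9/100}.
\]
By \eqref{eq:T2}, $\|E\|_2\lesssim T^{-1/2}\gamma^{a_2/2}$. So $\|U'\|_{L^2(|x_h|\sim\rho)}\la T^{-1/2}\gamma^{a_2/2}$.

Next we claim that
\[
\|U''\|_{L^2_{x_3}L^\infty(|x_h|\sim\rho)}\la(\rho T)^{-1/2}.
\]
For a fast $V''$ this is the $\cM_2$ bound. A slow $V''$ has $\Lambda''=\Lambda_*$, so it satisfies the same $L^2$ bound as $V'$. For it, and for $E''$, we use the Sobolev inequality
\[
\|g\|_{L^2_{x_3}L^\infty(|x_h|\sim\rho)}\la\rho^{-1/2}\|\Gamma^{\le2}g\|_{L^2(|x_h|\sim\rho)}.
\]
Now the divergence form of $Q$ and Bernstein's inequality from $L^1_{x_3}$ to $L^2_{x_3}$ give
\[
\|\cD_{12}\|_{L^2(S_\rho)}\la T\cdot rz^{1/2}\cdot T^{-1}\rho^{-1/2}\gamma^{a_2/2}\la\mathsf m\gamma^{1/2+a_2/2}.
\]
This proves \eqref{eq:shell} and completes the proof of Theorem~\ref{thm:dyadic}.\qed

\subsection{Global existence}
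\begin{proof}[Proof of Theorem~\ref{thm:main}]
The standard local theory gives a unique $H^N$ solution, which continues as long as $\int\|\nabla U\|_\infty\,dt$ is finite. Let $\eps_1=C_*\eps$ with $C_*$ large. For small $\eps$, the energy estimates show that Assumption~\ref{ass} holds with $T_*=4$. By \eqref{eq:crude}, $\|f_1\|_Z\le C\eps$.

Suppose that the assumption holds up to some $T_*$. Induction on $T$ with \eqref{eq:T3} gives $\|f_T\|_Z\le C\eps+C\eps_1^2\le\eps_1$ for all dyadic $T\le T_*$. So Theorem~\ref{thm:dyadic} applies on every $I_T$, and \eqref{eq:T2} improves (B).

To improve (A), note that $\|\Gamma^{\le2}V\|_\cA\le C\eps$ by Corollary~\ref{cor:table}. By \eqref{eq:T1} we can split $I_T$ into $O(T^{a_2})$ intervals, on each of which $\|Q(U)\|_{L^1L^2}\la\eps_1^2T^{-1/2-a_2}$. On each of them, \eqref{eq:str} and \eqref{eq:T2} give $\|\Gamma^{\le2}E\|_{L^2L^\infty}\la\eps_1^2T^{-1/2-a_2}$. Summing the squares,
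\[
\|\Gamma^{\le2}E\|_\cA\la\eps_1^2T^{-a_2/2}.
\]
Thus (A) and (B) hold with $\eps_1/2$ if $C_*$ is large and $\eps$ is small. By continuity they hold for all time, and the solution is global.

The decay estimate is (A), and the $H^N$ bound is part of Lemma~\ref{lem:energy}. Summing \eqref{eq:T2} shows that $f(t)$ converges in $L^2$ at the stated rate, with $a=a_2$. Interpolating \eqref{eq:T2} with the $H^N$ bound gives the uniform $H^{N-1}$ bound.
\end{proof}

\appendix
\section{Technical Lemmas}

\subsection{Proof of Lemma~\ref{lem:energy}}
By (A) and the local theory, $\int_0^t\|\Gamma^{\le2}U\|_\infty\lesssim\eps_1\log(2+t)$. The fields $\Gamma$ commute with the equations. They are divergence free, so integration by parts gives the Gagliardo--Nirenberg bound
\[
\|\Gamma^{k}U\,\Gamma^{l}U\|_2\lesssim\|\Gamma^{\le1}U\|_\infty\|\Gamma^{\le N}U\|_2\qquad(k,l\ge1,\ k+l\le N+1).
\]
The usual energy estimate now gives the first claim. The second follows from $\||D|^{-1}Q\|_2\lesssim\|U\|_\infty\|U\|_2$. For the third, Hardy's inequality shows that $\mathbb P$ is bounded for the weight $|x|$, and therefore
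\[
\tfrac d{dt}\|xU\|_2\lesssim\|U\|_2+\||D|^{-1}U\|_2+\|\nabla U\|_\infty\|xU\|_2 .
\]

For the last claim, let $\mathsf E_k$ be the $\ell^2$ sum of the norms $\|x^{\mathbf j}\p^{\mathbf k}U\|_2$ with $|\mathbf j|=|\mathbf k|\le k$. The Coriolis term is a skew-adjoint multiplier of degree zero, so its commutators with $x^{\mathbf j}\p^{\mathbf k}$ are bounded by $\mathsf E_{k-1}$. The Gagliardo--Nirenberg inequality for $\nabla U$ on dyadic annuli gives
\[
\||x|^k\,\nabla^lU\,\nabla^{k+1-l}U\|_2\lesssim\|\nabla U\|_\infty\mathsf E_k\qquad(1\le l\le k).
\]
This controls the commutators of $\p^{\mathbf k}$ with the transport terms. It also controls the nonlinear pressure $\pi'$. Indeed, $\Delta\pi'$ is quadratic in $\nabla U$, and Plancherel's theorem and Hardy's inequality give
\[
\||x|^k\nabla^{k+1}\pi'\|_2\lesssim\sum_{1\le l\le k}\||x|^l\nabla^{l-1}\Delta\pi'\|_2 .
\]
When a derivative falls on the weight we get $\||x|^{k-1}\nabla^kU\|_2\lesssim\mathsf E_k^{1-1/k}\|U\|_{H^k}^{1/k}$. Altogether,
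\[
\tfrac d{dt}\mathsf E_k\lesssim\|\nabla U\|_\infty\mathsf E_k+\mathsf E_{k-1}+\|U\|_{H^k}+\mathsf E_k^{1-1/k}\|U\|_{H^k}^{1/k}.
\]
By induction, $\mathsf E_k\lesssim\eps\jp t^{k+C_k\eps_1}$.\qed

\subsection{Proof of Lemma~\ref{lem:pieces}}
Write $\kappa'=d\kappa/dc=2(1-c^2)/(1+c^2)^2$. The Hessian computed in \cite{KY}, or differentiation of \eqref{eq:v}, gives
\[
\det\nabla^2\sigma=-(c')^3\theta\big(1-\theta^2(1+\kappa')\big),\qquad\p_3^2\sigma=\theta c'\big(3(1-\theta^2)+\theta^2\kappa'\big).
\]
For $r\le1$ we have $|c'|\sim|c|/r$, and $c(r\,\cdot)/|c(r)|$ is bounded in every $C^k$ norm on compact subsets of $(0,\infty)$. With the parameters $(r,z,z|c(r)|)$, the phase $\phi$ is therefore uniformly smooth, $|\nabla_h\phi|\sim|\eta_h|$, and
\[
|\det\nabla^2\phi|\sim|1-\theta^2(1+\kappa')|.
\]
Since $\kappa'\le2$, this is $\sim1$ for $|\theta|\le\frac12$.

On a fast branch $-\kappa'\sim r^2$, so the determinant is small only near the axis. There we use the parameters $(r\bar\vartheta,r,\bar\vartheta^2)$. In these variables
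\[
\sigma=\pm(1+\jp\xi)(1+\bar\vartheta^2|\eta_h|^2/\eta_3^2)^{-1/2}=\pm2+O(\bar\vartheta^2)
\]
in every $C^k$ norm. Again $|\nabla_h\phi|\sim|\eta_h|$, and now $|\det\nabla^2\phi|\sim1$. Wherever the determinant is $\sim1$, the inverse function theorem provides thin rings and small caps on which $\nabla\phi$ is a diffeomorphism.

It remains to treat the surface $\theta^2(1+\kappa')=1$ on a slow branch. By symmetry let $0<c<1$ and $\xi_3>0$. By \eqref{eq:v}, $(v_3,c)$ are coordinates in the meridian quadrant, and
\[
|v_h|^2=\mathsf P(v_3,c):=(v_3-c)(\kappa(c)-v_3),\qquad\kappa^{-1}(v_3)\le c\le v_3 .
\]
Since $\kappa'>0>\kappa''$ on $(0,1)$,
\[
\p_c\mathsf P=-(\kappa-c)\big(1-\theta^2(1+\kappa')\big),\qquad\p_c^2\mathsf P=-2\kappa'+(v_3-c)\kappa''\le-2\kappa'<0 .
\]
So the surface is the graph of the unique, nondegenerate maximum point $c_*(v_3)$ of $\mathsf P(v_3,\cdot)$. By Taylor's formula,
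\[
\mathsf y(v):=\mathsf P(v_3,c_*)-|v_h|^2=(c-c_*)^2H(v_3,c)
\]
with $H$ smooth and positive. Put $\sd=(c-c_*)H^{1/2}$. Then $|\xi_h|$ and $\xi_3$ are smooth functions of $(v_3,\sd)$, and $\xi_h$ has the direction of $v_h$. This defines $\Xi$. Since $v$ is even in $\xi$, the half $\xi_3<0$ gives $-\Xi$. The formula for $\p_3^2\sigma$ gives $|\p_3^2\phi|\sim1$. For $r\le1$ the construction is uniform after dividing $\xi,c,v,\sd$ by $r$, because $\kappa'\sim1$.

For $r\ge1$ the quantities $|c'|$, $|\kappa'|$ and $|1-c^2|$ are all $\gtrsim r^{-2}$. The same constructions then work on pieces of cross-section $r^{-C}$, with constants $O(r^C)$.

The kernel bounds on rings and caps follow from stationary phase. On folds the Hessian has rank at least two, which gives $|t|^{-1}$. For the two-dimensional kernel on a fold, stationary phase in $\eta_3$ gains $|t|^{-1/2}$. Up to a constant, the derivative of the remaining phase is $\pm(\mathsf P(v_3,c_*)-\sd^2)^{1/2}$, with $v_3$ fixed and $\sd$ as a coordinate. Its first and second derivatives do not vanish together. Van der Corput's lemma therefore gains a further $|t|^{-1/3}$.\qed

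\subsection{Proof of Lemma~\ref{lem:res}}
We first take $h=0$. Fix $\xi^0\ne0$, with phase speed $c_0$, and consider the solutions of
\[
\xi^1+\xi^2=\xi^0,\qquad\sigma_1+\sigma_2=\sigma_0,\qquad v^1=v^2=:v,\qquad v_h\ne0 .
\]
By \eqref{eq:v} all $\xi^j_h$ are multiples of $v_h$. After a rotation, which is fixed by $\xi^0$ unless $\xi_h^0=0$, we have $\xi^j=(k_j,0,z_j)$, with $k_jz_j\ne0$ for $j=1,2$. We now regard $v_h$ as a scalar. The equations are
\begin{equation}\label{eq:sys}
\begin{gathered}
k_1+k_2=k_0,\qquad z_1+z_2=z_0,\qquad z_1c_1+z_2c_2=z_0c_0,\\
k_j^2+z_j^2=\frac{4c_j^2}{(1-c_j^2)^2},\quad v_h=\fg(c_j)z_jk_j,\quad v_3=c_j+\fg(c_j)z_j^2\quad(j=1,2).
\end{gathered}
\end{equation}

\textbf{The velocity $v$ differs from $v^0(\xi^0)$.} Suppose not. Then $k_0\neq0$ and $c_jk_j=v_3k_j-v_hz_j$ for $j=0,1,2$. Together with the third equation in \eqref{eq:sys}, this gives
\[
(c_1-c_0)\xi^1+(c_2-c_0)\xi^2=0 .
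\]
So either all $c_j$ are equal, or all $\xi^j$ are collinear. Since $c_j=v_3-v_hz_j/k_j$, each alternative implies the other. But three collinear vectors of equal nonzero length cannot satisfy $\xi^1+\xi^2=\xi^0$.

\textbf{The system \eqref{eq:sys} has finitely many solutions.} If $z_0=0$, then $c_1=c_2$, hence $k_1=-k_2$ and $\xi^0=0$. So $z_0\ne0$. An infinite semialgebraic set of solutions contains an arc of an irreducible algebraic curve. Let $\Sigma$ be the compact Riemann surface of this curve. The unknowns are meromorphic functions on $\Sigma$ that satisfy \eqref{eq:sys} identically, and $(k_1,z_1)$ is not constant. At a point where $(k_j,z_j)$ is real and nonzero, $c_j$ takes one of the four real branch values. At such a point $v$ is real and finite, with $v_3\ne0$.

Suppose that $z_1$ is not constant, and evaluate at one of its zeros. If $c_1\in\{0,\infty\}$ there, then $k_1=0$ and $\xi^2=\xi^0$. So $v$ is real and finite, with $v_3\ne0$. This contradicts the identity $v_h^2=(v_3-c_1)(\kappa(c_1)-v_3)$, whose right side is $-v_3^2$ or $\infty$.

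If instead $c_1$ is finite and nonzero there, then $k_1\ne0$ and $c_2=c_0$. Hence $k_2^2=k_0^2$, so $k_2=-k_0\ne0$ and $k_1=2k_0$. Now $v_h=0$ from $j=1$, while $v_h\ne0$ from $j=2$. This is again a contradiction.

So $z_1,z_2$ are nonzero real constants, and $k_1$ has a zero on $\Sigma$. There both $\xi^j$ are real and nonzero, and $v_h=0$, which forces $k_0=0$. Then $k_2=-k_1$, so $\fg(c_1)z_1=-\fg(c_2)z_2$ identically. At the zero of $k_1$ we have $v_3=\kappa(c_1)=\kappa(c_2)$, so $c_2\in\{c_1,1/c_1\}$ and $z_1^2=z_2^2$. As $z_0\ne0$, it follows that $z_1=z_2$ and $\fg(c_2)=-\fg(c_1)$. This is impossible, since $\fg(c_1)\ne0$, $\fg(1/c)=-\fg(c)/c^2$ and $c_1^2\ne1$.

\textbf{The quantitative statement.} We use three standard facts from \cite{BCR}.
\begin{itemize}
\item Sets and functions defined from semialgebraic ones by first-order formulas are semialgebraic.
\item The finite fibres of a semialgebraic family have bounded cardinality.
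\item A positive semialgebraic function of $\nu>0$ is bounded below by a power of $\nu$ as $\nu\to0$.
\end{itemize}
For fixed $\nu$, the admissible $(\xi^0,\xi^1,\xi^2)$ form a compact set. Add $|v^1-v^0|$ to the expression that is bounded by $h$ in the definition of $\cV$. The sum has a positive minimum on this set, by the first step. The minimum is semialgebraic in $\nu$, so it is at least $2\nu^{A_1}$. This proves the first assertion.

By the second step, $\cV(\nu,0,\xi^0)$ lies in at most $n_0$ circles about the axis, with $n_0$ independent of $\nu$ and $\xi^0$. Fix $\nu$ and $B$. We claim that for some $h>0$ every set $\cV(\nu,h,\xi^0)$ lies within $\nu^B$ of $n_0$ such circles. Otherwise take counterexamples with $h_n\to0$ and $\xi^0_n\to\xi^0$. By compactness, these sets eventually lie within $\nu^B$ of $\cV(\nu,0,\xi^0)$, a contradiction. The supremum of the admissible $h\le1$ is therefore a positive semialgebraic function of $\nu$, and it exceeds some power $\nu^{A_2}$.\qed

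\begin{thebibliography}{GHPW23}

\bibitem[BCR98]{BCR} J.~Bochnak, M.~Coste, and M.-F.~Roy. \emph{Real Algebraic Geometry}. Springer, 1998.

\bibitem[BSS88]{BSS} C.~Bardos, C.~Sulem, and P.-L.~Sulem. Longtime dynamics of a conductive fluid in the presence of a strong magnetic field. \emph{Trans. Amer. Math. Soc.}, 305:175--191, 1988.

\bibitem[CY26]{CY} F.~Charve and Z.~Yao. Convergence rates for a rotating MHD system with evanescent viscosity. arXiv:2606.09354, 2026.

\bibitem[DIP17]{DIP} Y.~Deng, A.~D.~Ionescu, and B.~Pausader. The Euler--Maxwell system for electrons: global solutions in 2D. \emph{Arch. Ration. Mech. Anal.}, 225, 2017. arXiv:1605.05340.

\bibitem[FL26]{FL} M.~Fujii and Y.~Li. Refined decay estimates for global solutions to the rotating MHD equations. arXiv:2608.29794, 2026.

\bibitem[Gal14]{Gal} S.~Galtier. Weak turbulence theory for rotating magnetohydrodynamics and planetary dynamos. arXiv:1405.4091, 2014.

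\bibitem[GHPW23]{GHPW} Y.~Guo, C.~Huang, B.~Pausader, and K.~Widmayer. On the stabilizing effect of rotation in the 3d Euler equations. \emph{Comm. Pure Appl. Math.}, 76, 2023. arXiv:2010.10460.

\bibitem[GMS09]{GMS} P.~Germain, N.~Masmoudi, and J.~Shatah. Global solutions for 3D quadratic Schr\"odinger equations. \emph{Int. Math. Res. Not.}, 2009(3):414--432.

\bibitem[GPW23]{GPW} Y.~Guo, B.~Pausader, and K.~Widmayer. Global axisymmetric Euler flows with rotation. \emph{Invent. Math.}, 231:169--262, 2023.

\bibitem[HXY18]{HXY} L.-B.~He, L.~Xu, and P.~Yu. On global dynamics of three dimensional magnetohydrodynamics: nonlinear stability of Alfv\'en waves. \emph{Ann. PDE}, 4, 2018.

\bibitem[Kla85]{Kla} S.~Klainerman. Uniform decay estimates and the Lorentz invariance of the classical wave equation. \emph{Comm. Pure Appl. Math.}, 38:321--332, 1985.

\bibitem[KT98]{KT} M.~Keel and T.~Tao. Endpoint Strichartz estimates. \emph{Amer. J. Math.}, 120:955--980, 1998.

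\bibitem[KY26]{KY} N.~Knobel and Z.~Yao. Dispersion of Magnetic-Coriolis waves. arXiv:2611.06200, 2026.

\bibitem[Leh54]{Leh} B.~Lehnert. Magnetohydrodynamic waves under the action of the Coriolis force. \emph{Astrophys. J.}, 119:647, 1954.

\bibitem[RT24]{RT} X.~Ren and G.~Tian. Global solutions to the Euler-Coriolis system. arXiv:2405.18390, 2024.

\bibitem[Sha85]{Sha} J.~Shatah. Normal forms and quadratic nonlinear Klein-Gordon equations. \emph{Comm. Pure Appl. Math.}, 38:685--696, 1985.

\bibitem[WZ17]{WZ} D.~Wei and Z.~Zhang. Global well-posedness of the MHD equations in a homogeneous magnetic field. \emph{Anal. PDE}, 10:1361--1406, 2017.

\end{thebibliography}
\end{document}
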